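\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\title{Instantaneous front formation and non-existence of regular weak solutions for generalized SQG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the generalized surface quasi-geostrophic equation
\begin{equation*}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=\nabla^\perp\Lambda^{-1+\gamma}\theta,\qquad \gamma\in(-1,1),
\end{equation*}
which is locally well-posed in $H^s(\R^2)$ for $s>2+\gamma$.

We construct a compactly supported datum that lies in $H^\beta$ for every $\beta<2+\gamma$ and has no bounded integrable weak solution in $L^2_tH^s_x$, on any time interval, for any $s>\frac12+\max\{\gamma,0\}$. For SQG ($\gamma=0$) the datum is H\"older continuous of every order less than one, and it has no such solution in $L^3_tB^s_{3,\infty}$ for any $s$ above the Onsager exponent $\frac13$.

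For $\gamma\le0$ we also construct a datum in the same Sobolev and H\"older spaces for which every vanishing viscosity limit lies outside all H\"older spaces at every positive time. The loss is caused by a front that sharpens at a saddle of a rotating pair of vortices. The estimates are made directly on weak solutions and use no symmetry.
\end{abstract}

\tableofcontents

\section{Introduction}
The surface quasi-geostrophic (SQG) equation describes the temperature on the boundary of a rapidly rotating stratified fluid. Constantin, Majda and Tabak \cite{CMT} studied it as a model for the formation of fronts, that is, of near discontinuities of the temperature along a curve, and proposed a hyperbolic saddle as the mechanism.

Below the well-posedness threshold, solutions can lose some regularity instantly. In the known examples the loss is partial, and the solution survives as a classical one in a larger space. This leaves open whether a datum that is only slightly supercritical must have a reasonably regular solution. We show that it need not.

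For $\gamma\in(-1,1)$, the generalized SQG equation ($\gamma$-gSQG) is
\begin{equation}\label{gSQG}
\left\{\begin{array}{l}
\partial_t\theta+v(\theta)\cdot\nabla\theta=0,\\[1mm]
v(\theta)=\nabla^\perp\Lambda^{-1+\gamma}\theta,\qquad \nabla^\perp=(-\partial_2,\partial_1),\quad\Lambda=(-\Delta)^{1/2},\\[1mm]
\theta(\cdot,0)=\theta_0 .
\end{array}\right.
\end{equation}
The value $\gamma=0$ gives SQG, and the endpoint $\gamma=-1$ is the 2D Euler equation. After multiplying $\theta$ by a positive constant we may write
\begin{equation*}
v(\theta)=\nabla^\perp(G*\theta),\qquad G(x)=|x|^{-\kappa},\qquad \kappa=1+\gamma\in(0,2),
\end{equation*}
and we keep this normalization throughout. The earlier results closest to ours are the following.
\begin{itemize}
\item \textbf{Well-posedness.} Equation \eqref{gSQG} is locally well-posed in $H^s$ for $s>2+\gamma$ (see \cite{CCCGW,HKZ} and the references in \cite{CDLM}). SQG is also locally well-posed in $C^{1,\alpha}\cap L^q$ \cite{Wu}.
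\item \textbf{Ill-posedness in Sobolev spaces.} For SQG, C\'ordoba and Mart\'inez-Zoroa \cite{CM} proved strong ill-posedness in $H^\beta$ for $\frac32<\beta\le2$. The critical case on the torus is treated in \cite{JK}. Our starting point is the work of C\'ordoba, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CLM}. For all $\gamma\in(-1,1)$ and $\beta\in[1,2+\gamma)\cap(\frac32+\gamma,2+\gamma)$, they construct a solution that leaves $H^\beta$ instantly and stays in $H^{\frac32+\gamma}$.
\item \textbf{Size of the loss.} C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} obtained SQG solutions whose Sobolev exponent decreases continuously in time. Chen, Miao and Xie \cite{CMX} obtained a jump: for $1<\beta<2$, their solution starts in $H^\beta$ and leaves $H^s$ for all $s>\frac{\beta(3-\beta)}{1+2\beta-\beta^2}$. This exponent exceeds $1$ and tends to $2$ as $\beta\to2$, and the solution remains classical and H\"older continuous. Much larger losses are known for passive scalars, where the velocity can be prescribed \cite{ACM}.
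\item \textbf{Fronts and singularities.} Under a geometric assumption on the level sets, a saddle cannot close in finite time \cite{Cor}. He and Kiselev \cite{HK} found smooth solutions that either blow up or have exponentially growing derivatives. For $\gamma\in(0,1)$, blow-up with a force in the well-posedness class is proved in \cite{CDLM}.
\item \textbf{Weak solutions.} Global weak solutions exist \cite{Res,CCCGW}, and very rough ones are not unique \cite{DGR,IL}. For SQG, the argument of \cite{CET} shows that the $L^2$ norm is conserved in $L^3_tB^s_{3,\infty}$ when $s>\frac13$.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item We put $\gamma_+=\max\{\gamma,0\}$, $e_2=(0,1)$ and $K=\nabla^\perp G$. The ball of center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. Supports are essential supports.
\item The energy of $f$ is $E(f)=\iint G(x-y)f(x)f(y)\,dx\,dy$.
\item For $0<s<2$ and $1\le p\le\infty$ we use the seminorm of $B^s_{p,\infty}$,
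\[
[f]_{s,p}=\sup_{z\neq0}|z|^{-s}\|f(\cdot+z)-2f+f(\cdot-z)\|_{L^p}.
\]
It is controlled by the $H^s$ norm if $p=2$ and by the $C^s$ norm if $p=\infty$. Our results concern the exponents
\begin{equation}\label{range}
1\le p\le\infty,\qquad \gamma_++\frac1p<s<2 .
\end{equation}
\item Unless we say otherwise, $c$ and $C$ are positive constants that depend only on $\gamma$.
\end{itemize}

\subsection{Main results}
\begin{dfn}\label{def}
A \emph{weak solution} on $[0,t_0]$ is a function $\theta\in L^\infty(0,t_0;L^1\cap L^\infty)$, weakly continuous in time, with $v(\theta)\in L^2_{loc}(\R^2\times[0,t_0])$, that solves \eqref{gSQG} in distributions. It is \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[(a)] $\theta\ge0$.
\item[(b)] Each isolated part of $\theta$ obeys the maximum principle. Precisely, let $0\le\varphi\le1$ be compactly supported, smooth in $x$ and Lipschitz in time. If $\theta=0$ on $\{0<\varphi<1\}$ during $[0,t]$, then $\theta(\cdot,t)\le\sup_{\{\varphi(\cdot,0)>0\}}\theta_0$ on $\{\varphi(\cdot,t)>0\}$.
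\end{itemize}
\end{dfn}
The condition on $v(\theta)$ is automatic for $\gamma\le0$. In that range, every vanishing viscosity limit with a nonnegative datum is admissible (Lemma \ref{adm}). In particular, global admissible solutions exist.

\begin{thm}[Strong ill-posedness down to the regularity of a front]\label{T1}
Let $\gamma\in(-1,1)$, $0\le\beta<2+\gamma$ and $0<c_0<1$, and let $(s,p)$ satisfy \eqref{range}. There is $0\le\theta_0\in C_c^\infty(\R^2)$ with $\|\theta_0\|_{H^\beta}\le c_0$ such that every admissible solution satisfies $[\theta(t)]_{s,p}\ge1/c_0$ at all times $t\in[c_0,1/c_0]$ at which it is defined.
\end{thm}

\begin{thm}[Instantaneous loss of regularity]\label{T2}
Let $\gamma\in(-1,1)$. There are nonnegative integrable data $\theta_0^{\rm I}$ and $\theta_0^{\rm II}$ that belong to $H^\beta$ for all $\beta<2+\gamma$ and to $C^\alpha$ for all $\alpha<1+\gamma$, are as small as we wish in any one of these spaces, and have the following properties for all $(s,p)$ in \eqref{range}.
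\begin{itemize}
\item[(I)] $\theta^{\rm I}_0\in C^\infty(\R^2)$, and every admissible solution on $[0,t_0]$ with this datum satisfies $[\theta(t)]_{s,p}=\infty$ for all $t\in(0,t_0]$.
\item[(II)] $\theta_0^{\rm II}$ has compact support and is smooth outside the origin. For any $t_0>0$, every admissible solution on $[0,t_0]$ with this datum satisfies $\int_0^{t_0}[\theta(t)]_{s,p}\,dt=\infty$.
\end{itemize}
In particular, if $\gamma\le0$, every vanishing viscosity limit with datum $\theta_0^{\rm I}$ lies outside $C^\alpha$ for all $\alpha>0$, and outside $H^s$ for all $s>\frac12$, at every positive time.
\end{thm}

The third theorem does not assume admissibility.

\begin{thm}[Non-existence of regular weak solutions]\label{T3}
Let $\gamma\in(-1,1)$ and $t_0>0$. There is no weak solution with datum $\theta_0^{\rm I}$ or $\theta_0^{\rm II}$ in any of the spaces
\begin{equation}\label{classes}
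\begin{array}{ll}
L^2(0,t_0;H^s),& s>\frac12+\gamma_+,\\[1mm]
L^3(0,t_0;B^s_{3,\infty}),& s>\frac13+\gamma_+,\\[1mm]
L^\infty(0,t_0;C^s),& s>\max\{\gamma,\frac{1+\gamma}3\}.
\end{array}
\end{equation}
\end{thm}

\begin{rmk}
For SQG, a datum that misses the critical spaces $H^2$ and $C^1$ by less than any positive number of derivatives thus forces every weak solution out of the classes $L^3_tB^s_{3,\infty}$, $s>\frac13$. The threshold $s=1/p$ in \eqref{range} is the regularity of a jump across a curve.
\end{rmk}

\begin{rmk}
We do not treat data in $H^{2+\gamma}$, we do not prove blow-up from smooth data, and we do not claim that \eqref{range} is optimal. Unlike \cite{CLM,CMX}, we have no uniqueness statement, and instead prove the loss for all admissible solutions. For $\gamma>0$ we do not know whether admissible solutions exist on the time intervals in question. Theorem \ref{T3} does not depend on this.
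\end{rmk}

\subsection{Sketch of the proof}
Let $L$ be large. We build a smooth datum whose norms are at most $L^C$ and which develops a front of width $L^{-M}$. Here $M$ is arbitrary and $C$ does not depend on $M$. Since $H^\beta$ is supercritical, a rescaling removes the factor $L^C$.

The datum consists of two concentrated positive vortices of very different strengths, and a wide plateau of tiny height $a$. The vortices rotate rigidly. In the rotating frame there are two saddles near the weaker one, like the Lagrange points in Hill's lunar problem. They lie on slightly different streamlines. For this reason, the fluid that leaves the outer saddle does not come back to it before time $L$. We place the plateau so that this saddle receives the value $a$ from one side and the value $0$ from the other.

Three estimates turn this picture into a proof.
\begin{itemize}
\item The pair almost maximizes an almost conserved functional, so very little mass leaves the cores. Confinement by energy is a classical idea, see \cite{Tur,BNL}.
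\item Where $\theta$ takes an extreme value, a small error in mass can be improved to no error at all. We combine the symmetrization used to confine positive vorticity \cite{MP,ISG} with a De Giorgi iteration. This keeps the vortices isolated, and shows that the incoming values are exactly $0$ and $a$.
\item Near the saddle we compare $\theta/a$ with a sharp front $\ind_{\{y>g(x,t)\}}$ by means of
\[
P=\iint\big(y-g\big)\big(\ind_{\{y>g\}}-\theta/a\big)\,dx\,dy\ge0 .
\]
This is a local form of the functionals used for the stability of vortex patches \cite{WP,SV}. The saddle makes $P$ decay exponentially, while the self-interaction of the front nearly conserves it. We shrink the window, correct $g$, and repeat the argument $2M$ times.
\end{itemize}

\subsubsection{Differences with the earlier constructions}
In \cite{CM,CLM,CMX} a radial vortex shears an oscillation, and the error is controlled in a space where the equation is well-posed. A shear increases frequencies only linearly in time, which limits the loss. A saddle increases them exponentially, but the strain produced by the front then becomes far larger than the strain that drives it, and we do not know that the solution stays smooth. None of our estimates involves a derivative of $\theta$, so they remain valid after a possible singularity.

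\subsection{Outline of the paper}
Subsection \ref{tech} contains three general lemmas, one for each estimate above. In Subsection \ref{block} we construct the datum and control the vortices and the plateau. Theorem \ref{T1} is proved in Subsection \ref{proof1}. In Section \ref{non} we glue infinitely many copies of the datum and prove Theorems \ref{T2} and \ref{T3}.

\section{Strong ill-posedness}
\subsection{Technical lemmas}\label{tech}
For $f\in L^1\cap L^\infty$, splitting the convolution at a suitable radius gives
\begin{equation}\label{pot}
\|G*f\|_{L^\infty}\le C\|f\|_{L^\infty}^{\kappa/2}\|f\|_{L^1}^{1-\kappa/2}.
\end{equation}
Suppose also that $\varphi\in C^2_c$ and that $v(f)$ is integrable near $\supp\varphi$. Mollifying $f$ and using that $K$ is odd, we get
\begin{equation}\label{sym}
\int f\,v(f)\cdot\nabla\varphi=\frac12\iint K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)f(x)f(y)\,dx\,dy
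=O\big(\|\nabla^2\varphi\|_{L^\infty}E(|f|)\big).
\end{equation}
In the lemmas below, solutions of transport equations are distributional and weakly continuous in time, and their velocities are locally integrable.

\begin{lma}[Persistence of vacuum]\label{vac}
Let $0\le D\le A$ and $\|D(t)\|_{L^1}\le m$ for $t\in[0,\tau]$, and let $x(t)$ be a Lipschitz curve. Assume that, in the tube $|x-x(t)|<r$,
\[
\partial_tD+\dv\big((b\pm v(D))D\big)=0,\qquad |b-\dot x(t)|\le\frac r{8\tau},\qquad D(\cdot,0)=0 .
\]
There is $c>0$ such that, if
\begin{equation}\label{vacsmall}
\tau\big(A^{\kappa/2}m^{1-\kappa/2}r^{-2}+m\,r^{-2-\kappa}\big)\le c,
\end{equation}
then $D(t)=0$ in $B_{r/4}(x(t))$ for all $t\in[0,\tau]$.
\end{lma}
\begin{proof}
For $k\ge0$, let $B^k(t)$ be the ball of center $x(t)$ and radius $r(\frac12+2^{-k-1})-\frac{rt}{4\tau}$. Let $B^{-1}=\R^2$ and $m_k=\sup_t\int_{B^k(t)}D$. Fix $0<\varrho\le\frac1{16}$ with $\varrho^{1-\kappa/2}\le\frac14$. It is enough to prove that $m_k\le m\varrho^{k-1}$ for all $k$. This is clear for $k\le1$. Assume that it holds up to some $k\ge1$.

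Write $D=D'+D''$ with $D'=D\ind_{B^{k-1}}$. For $j\le k-1$, the set $B^{j-1}\setminus B^j$ is at distance at least $2^{-j-2}r$ from $B^k$. Hence, on $B^k$,
\[
|v(D'')|\le C\sum_{j=0}^{k-1}m_{j-1}(2^j/r)^{1+\kappa}\le Cm\,r^{-1-\kappa}\le\frac r{8\tau}.
\]
Let $\varphi$ be a nonincreasing function of $|x-x(t)|+\frac{rt}{4\tau}$, equal to $1$ on $B^{k+1}$ and to $0$ outside $B^k$, with $|\nabla^2\varphi|\le C4^kr^{-2}$. Then $\partial_t\varphi+(b\pm v(D''))\cdot\nabla\varphi\le0$. We test the equation with $\varphi$ and apply \eqref{sym} and \eqref{pot} to $D'$. This gives
\[
m_{k+1}\le C\tau4^kr^{-2}A^{\kappa/2}m_{k-1}^{2-\kappa/2}\le Cc\,4^k\varrho^{(k-2)(1-\kappa/2)}\,m\varrho^{k-2}\le m\varrho^k
\]
if $c$ is small.
\end{proof}

Take $b=0$ and a constant curve. For a nonnegative weak solution with $\|\theta(t)\|_{L^1}+\|\theta(t)\|_{L^\infty}\le A$, the lemma gives
\begin{equation}\label{speed}
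\theta(t_1)=0\text{ in }B_r(x)\quad\Longrightarrow\quad\theta(t)=0\text{ in }B_{r/4}(x)\ \text{ for }0\le t-t_1\le\frac cA\min\{r^2,r^4\}.
\end{equation}

Next, let $\mathcal K_\rho=\{\omega:0\le\omega\le\rho^{-2},\ \int\omega=1\}$. By the Riesz rearrangement inequality, the maximum of $E$ on $\mathcal K_\rho$ is attained by $\rho^{-2}$ times the indicator of a disc. We denote it by $E_*=e_*\rho^{-\kappa}$.

\begin{lma}[Returning mass to the core]\label{core}
There are $R,c>0$ with the following property. Let $\omega\in\mathcal K_\rho$ have compact support and $E(\omega)\ge(1-c)E_*$. Then there are $y\in\R^2$ and $\tilde\omega\in\mathcal K_\rho$, supported in $B_{2R\rho}(y)$, such that, with $m=\int_{|x-y|>R\rho}\omega$,
\[
E(\tilde\omega)\ge E(\omega)+\tfrac12mE_*,\qquad
\Big|\int\varphi\,(\tilde\omega-\omega)\Big|\le Cm\,(\rho+\operatorname{diam}\supp\omega)\operatorname{Lip}\varphi
\]
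for every Lipschitz function $\varphi$.
\end{lma}
\begin{proof}
By scaling we may take $\rho=1$. We start with a concentration argument in the manner of \cite{Lions}. Since $E(\omega)\ge e_*/2$, there is $y$ with $G*\omega(y)\ge e_*/2$. By \eqref{pot}, there are constants $R_0,\mu_0>0$ such that $B_{R_0}(y)$ has mass at least $\mu_0$.

Let $n\ge R_0$ be an integer. One of the annuli $\{jn\le|x-y|<(j+1)n\}$, $1\le j\le n$, has mass at most $1/n$. Let $\mu\le1-\mu_0$ be the mass beyond it. A function with values in $[0,1]$ and mass $\mu$ has energy at most $e_*\mu^{2-\kappa/2}$. Therefore
\[
(1-c)e_*\le e_*\big((1-\mu)^{2-\kappa/2}+\mu^{2-\kappa/2}\big)+C/n+2n^{-\kappa}.
\]
Since $2-\kappa/2>1$, the number $\mu+1/n$ is as small as we wish when $n$ is large and $c$ is small. Using \eqref{pot} again, we can fix $c$ and $R$ so that $m\le\frac18$ and $G*\omega\le e_*/8$ outside $B_R(y)$.

Let $\omega'=\omega\ind_{B_R(y)}$. Then $E(\omega')\ge E(\omega)-me_*/4\ge\frac34e_*$. The function
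\[
\tilde\omega(x)=\omega'\big(y+\sqrt{1-m}\,(x-y)\big)
\]
belongs to $\mathcal K_1$, and
\[
E(\tilde\omega)=(1-m)^{-2+\kappa/2}E(\omega')\ge(1+m)E(\omega')\ge E(\omega)+\tfrac12me_*.
\]
For the last estimate we may assume $\varphi(y)=0$. Then $|\int\varphi(\tilde\omega-\omega')|\le Cm\operatorname{Lip}\varphi$ by a change of variables, and $|\int\varphi(\omega-\omega')|\le m(R+\operatorname{diam}\supp\omega)\operatorname{Lip}\varphi$.
\end{proof}

In the next lemma, points of the plane are written $(x,y)$. We put $Q=(-2,2)^2$ and $Q'=(-1,1)^2$.

\begin{lma}[Sharpening of a front]\label{front}
Let $M\in\mathbb N$, $N=4M+2$, $\gamma'\in(\gamma_+,1)$, $\lambda>0$ and $\sigma\in\R$. Let $f:\R^2\times[0,T]\to[0,1]$ vanish outside $Q$ and solve
\[
\partial_tf+\dv\big((b+\mu v(f))f\big)=0,\qquad\dv b=0\qquad\text{in }Q'.
\]
Assume that, at all times,
\[
\|b-(\lambda x+\sigma y,-\lambda y)\|_{C^N(Q')}\le\varepsilon,\qquad0\le\mu\le\varepsilon^{1+M\gamma'},\qquad f=\ind_{\{y>0\}}\ \text{ on }Q\cap\{|y|>\varepsilon\}.
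\]
If $\varepsilon$ is small enough, then for each $t\in[2M\lambda^{-1}\log\frac1\varepsilon,T]$ there is a function $g(x)$ with $|g|\le C\varepsilon$ and
\[
\int_{-1/2}^{1/2}\int_{-2}^2\big|f(x,y,t)-\ind_{\{y>g(x)\}}\big|\,dy\,dx\le C\varepsilon^M .
\]
Here and in the proof, the constants and the smallness of $\varepsilon$ depend on $\gamma$, $\gamma'$, $M$ and on upper bounds for $\lambda$, $\lambda^{-1}$, $|\sigma|$.
\end{lma}
\begin{proof}
\emph{Step 1. Sharp fronts.} Let $g$ be supported in $[-1,1]$ and small in $C^2$. Put $H_g=\ind_{Q\cap\{y>g(x)\}}$ and $\eta=y-g(x)$. Computing $\nabla^\perp H_g$, we find in $Q'$
\[
v(H_g)=v_0-\int_{-2}^2\big(1,g'(x')\big)\,G\big(x-x',y-g(x')\big)\,dx'.
\]
The field $v_0$ comes from the sides of $Q$. It is smooth on $\overline{Q'}$ and independent of $g$. On bounded sets $G(z)\le C|z|^{-1-\gamma'}$, so $|v(H_g)|\le C|\eta|^{-\gamma'}$. Moreover,
\[
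(v(H_g)-v_0)\cdot\nabla\eta=\mathcal N[g](x,\eta):=\int_{-2}^2\big(g'(x)-g'(x')\big)\,G\big(x-x',\eta+g(x)-g(x')\big)\,dx',
\]
and
\begin{equation}\label{Neta}
|\mathcal N[g](x,\eta)-\mathcal N[g](x,0)|\le C\int_{-3}^3|z|^{-\gamma'}\min\{1,|\eta|/|z|\}\,dz\le C|\eta|^{1-\gamma'}.
\end{equation}
With $z=x-x'$, the integrand of $\mathcal N[g](x,0)$ is $z|z|^{-\kappa}$ times a smooth function of the difference quotients of $g$ and $g'$. Since $\kappa<2$, the map $g\mapsto\mathcal N[g](\cdot,0)$ is Lipschitz from bounded sets of $C^{j+2}$ to $C^j(-1,1)$.

The function $D=H_g-f$ has the sign of $\eta$, and $|D|\le1$. For an interval $J$, set $P(g,J)=\iint_{x\in J}\eta D$. On each vertical line, $(\int|D|\,dy)^2\le4\int\eta D\,dy$. It follows that if $P(g,J)\le C\ell^2$ with $\ell\le1$, then $D_J=D\ind_{\{x\in J\}}$ satisfies
\begin{equation}\label{Dbounds}
\|D_J\|_{L^1}\le C\ell,\qquad\iint|\eta|^{1-\gamma'}|D_J|\le C\ell^{2-\gamma'},\qquad E(|D_J|)\le C\ell^{2-\gamma'}.
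\end{equation}
For the second bound we split at $|\eta|=\ell$. In the third, pairs of points at distance less than $\ell$ contribute at most $C\ell^{1-\gamma'}\|D_J\|_{L^1}$. For the other pairs $G\le C(\ell+|x-x'|)^{-1-\gamma'}$, and we apply Young's inequality to the function $\int|D_J|\,dy$, whose $L^2$ norm is at most $C\ell$.

\emph{Step 2. The induction.} Fix open intervals centered at the origin,
\[
(-1,1)=J_0\Supset J_0'\Supset J_1\Supset J_1'\Supset\dots\Supset J_{2M}'\Supset(-\tfrac12,\tfrac12).
\]
Let $\ell_k=\varepsilon^{k/2}$, $t_k=k\lambda^{-1}\log\frac1\varepsilon$ and $N_k=N-2k$. Given $g_k(x,t)$, put $D_k=H_{g_k}-f$ and
\[
B^k=b-(\lambda x+\sigma y,-\lambda y)+\mu v_0-\mu v\big(D_k\ind_{\{x\notin J_k\}}\big).
\]
This field is $O(\varepsilon)$ in $C^N(J\times(-1,1))$ for each fixed $J\Subset J_k$. Define
\begin{align*}
\mathcal P_k[g]&=\sigma gg'+B^k_1(x,g)\,g'-B^k_2(x,g)-\mu\,\mathcal N[g](x,0),\\
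r_k[g]&=\partial_tg+\lambda(xg)'+\mathcal P_k[g].
\end{align*}
For $0\le k\le2M$ we construct $g_k$ on $[t_k,T]$, Lipschitz in time and supported in $[-1,1]$, such that at all these times
\begin{equation}\label{ind}
\|g_k\|_{C^{N_k}}\le C\varepsilon,\qquad P(g_k,J_k)\le C\ell_k^2,\qquad\|r_k[g_k]\|_{C^{N_k-2}(J_k')}\le C\varepsilon\ell_k .
\end{equation}
The last bound is understood for almost every time. The choice $g_0=0$ satisfies \eqref{ind}, and the case $k=2M$ proves the lemma by \eqref{Dbounds}. Assume \eqref{ind} for some $k<2M$.

\emph{Step 3. Decay of $P$.} Let $\eta=y-g_k$. Take $\chi(x)\ge0$ even, nonincreasing in $|x|$, supported in $J_k'$ and equal to $1$ on $J_{k+1}$. Let $\varphi$ be $\chi\eta$ times a nonnegative cutoff in $y$ that is supported in $(-1,1)$ and equals $1$ for $|y|\le\frac12$. The latter cutoff plays no role below, since $D_k$ is supported in $|y|\le C\varepsilon$.

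Write $U=b+\mu v(f)$. We have $H_{g_k}\varphi=\varphi_+$ and $\int U\cdot\nabla\varphi_+=0$. Together with the equation for $f$, this gives
\[
\frac d{dt}\iint\varphi D_k=\iint D_k\,(\partial_t+U\cdot\nabla)\varphi .
\]
Let $\tilde D=D_k\ind_{\{x\in J_k\}}$. Then $U=\bar U-\mu v(\tilde D)$, where
\[
\bar U=(\lambda x+\sigma y,-\lambda y)+B^k+\mu\big(v(H_{g_k})-v_0\big).
\]
By \eqref{sym}, the term $\mu v(\tilde D)$ contributes at most $C\mu E(|\tilde D|)$. By \eqref{Neta} and the bound on $v(H_{g_k})$, for $x\in J_k'$,
\begin{align*}
(\partial_t+\bar U\cdot\nabla)\eta&=-\lambda\eta-r_k[g_k]+O\big(\varepsilon|\eta|+\mu|\eta|^{1-\gamma'}\big),\\
\eta\,\bar U\cdot\nabla\chi&=(\lambda x+\sigma y)\chi'\,\eta+O\big(\varepsilon|\eta|+\mu|\eta|^{1-\gamma'}\big).
\end{align*}
On the support of $\chi'D_k$ we have $|x|\ge\frac12$ and $|y|\le C\varepsilon$. Hence $(\lambda x+\sigma y)\chi'\,\eta D_k\le0$. Using \eqref{Dbounds}, \eqref{ind} and $\mu\ell_k^{-\gamma'}\le\varepsilon$, we obtain
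\[
\frac d{dt}\iint\varphi D_k\le-\lambda\iint\varphi D_k+C\varepsilon\ell_k^2 .
\]
Consequently $P(g_k,J_{k+1})\le C\varepsilon\ell_k^2=C\ell_{k+1}^2$ for $t\ge t_{k+1}$.

\emph{Step 4. Correction of the front.} Fix a centered interval $J$ with $J_{k+1}'\Subset J\Subset J_{k+1}$. We will change $g_k$ only inside $J$, so $B^{k+1}$ is already determined:
\[
B^{k+1}-B^k=-\mu v\big(D_k\ind_{\{x\in J_k\setminus J_{k+1}\}}\big).
\]
By \eqref{Dbounds}, this difference is $O(\varepsilon\ell_k)$ in $C^N(J\times(-1,1))$. Hence $r=r_{k+1}[g_k]$ is $O(\varepsilon\ell_k)$ in $C^{N_{k+1}}(J)$. The same is true of
\[
\tilde g(x,t)=-\int_{t_k}^te^{-\lambda(t-t')}\,r\big(xe^{-\lambda(t-t')},t'\big)\,dt',
\]
which solves $\partial_t\tilde g+\lambda(x\tilde g)'=-r$ in $J$.

Set $g_{k+1}=g_k+\tilde\chi\tilde g$, where $\tilde\chi\in C_c^\infty(J)$ equals $1$ on $J_{k+1}'$. On $J_{k+1}'$ we then have
\[
r_{k+1}[g_{k+1}]=\mathcal P_{k+1}[g_{k+1}]-\mathcal P_{k+1}[g_k].
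\]
By Step 1, the $C^{N_{k+1}-2}$ norm of this difference is at most $C\varepsilon\|\tilde\chi\tilde g\|_{C^{N_{k+1}}}\le C\varepsilon^2\ell_k$. Finally, \eqref{Dbounds} gives $P(g_{k+1},J_{k+1})\le C(\ell_{k+1}^2+\|\tilde g\|_{L^\infty}^2)$. This proves \eqref{ind} for $k+1$.
\end{proof}

\subsection{Two vortices and a plateau}\label{block}
Fix $M\in\mathbb N$ and $\gamma'\in(\gamma_+,1)$, and let $N=4M+2$. From now on $L$ is large depending on $\gamma$, $\gamma'$ and $M$. We set
\[
X=L^{10},\qquad\Gamma=\frac{X^{2+\kappa}}{2+\kappa},\qquad\delta=X^{-2},\qquad\rho=L^{-k_1},\qquad\Delta=\rho^{\frac{1+\kappa}{1-\kappa/2}},\qquad a=L^{-k_2-M\gamma'}.
\]
The vortices will have masses $1$ and $\Gamma$, cores of size $\rho$, and mutual distance close to $X$. The exponent $k_1$ is chosen large first, and $k_2$ afterwards. Both depend only on $\gamma$. In expressions of the form $L^C$, the constant $C$ is independent of $k_1$ and $k_2$.

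\subsubsection*{The vortices}
Let $\mathcal A$ be the set of pairs $(\omega_1,\omega_2)\in\mathcal K_\rho^2$ whose centers of mass $z_1,z_2$ satisfy
\[
\supp\omega_i\subset B_{X/4}(z_i),\qquad\big||z_1-z_2|-X\big|\le1.
\]
With $\omega=\omega_1+\Gamma\omega_2$, define
\[
I(\omega)=\iint|x-y|^2\omega(x)\omega(y)\,dx\,dy,\qquad
\mathcal F=E(\omega)-\rho^{-\kappa/2}\,|I(\omega)-2\Gamma X^2|,\qquad\mathcal F_*=\sup_{\mathcal A}\mathcal F .
\]

\begin{lma}\label{pair}
Every pair in $\mathcal A$ with $\mathcal F\ge\mathcal F_*-\Delta$ satisfies
\begin{equation}\label{conc}
\int_{|x-z_i|>L^C\rho}\omega_i\le\Delta,\qquad\big||z_1-z_2|-X\big|\le L^C\rho^{\kappa/2}.
\end{equation}
There is a smooth pair $(\omega_1^0,\omega_2^0)\in\mathcal A$ with $\mathcal F\ge\mathcal F_*-\Delta/2$, $\supp\omega^0_i\subset B_{C\rho}(z_i)$ and $\|\omega_i^0\|_{C^4}\le\rho^{-C}$.
\end{lma}
\begin{proof}
On $\mathcal A$ we have $E(\omega)=E(\omega_1)+\Gamma^2E(\omega_2)+O(L^C)$ and
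\[
I(\omega)=2\Gamma|z_1-z_2|^2+2(1+\Gamma)\int\big(|x-z_1|^2\omega_1+\Gamma|x-z_2|^2\omega_2\big).
\]
Testing with two discs gives $\mathcal F_*\ge(1+\Gamma^2)E_*-L^C$. So a pair with $\mathcal F\ge\mathcal F_*-\Delta$ satisfies
\[
E(\omega_i)\ge E_*-L^C,\qquad|I(\omega)-2\Gamma X^2|\le L^C\rho^{\kappa/2}.
\]
Apply Lemma \ref{core} to $\omega_i$. Since $E(\tilde\omega_i)\le E_*$, the outer mass satisfies $m_i\le L^C\rho^\kappa$. The second moments are therefore at most $L^C\rho^\kappa$, and the second bound in \eqref{conc} follows.

In particular, the pair stays in $\mathcal A$ when $\omega_i$ is replaced by $\tilde\omega_i$. This replacement changes the interaction energy and $I$ by at most $L^Cm_i$. It thus increases $\mathcal F$ by at least
\[
m_i\big(\tfrac12e_*\rho^{-\kappa}-L^C\rho^{-\kappa/2}\big)\ge m_i.
\]
Hence $m_i\le\Delta\le\rho$. It follows that the point $y$ of Lemma \ref{core} is within $L^C\rho$ of $z_i$, which gives the first bound.

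For the last statement, take a pair with $\mathcal F\ge\mathcal F_*-\Delta/4$ and replace both functions as above. Then convolve them with a radial mollifier at a scale equal to a large fixed power of $\rho$. The potentials $G*\omega_i$ are H\"older continuous with norms at most $\rho^{-C}$, so $\mathcal F$ changes by less than $\Delta/4$.
\end{proof}
After a rigid motion, we assume that this smooth pair has $z_1=0$ and has $z_2$ on the negative $x_2$-axis.

\subsubsection*{The model flow}
Consider point vortices of masses $1$ and $\Gamma$ at points $z_1,z_2$ with $|z_1-z_2|=X$. They move by
\begin{equation}\label{pv}
\dot z_1=\Gamma K(z_1-z_2),\qquad\dot z_2=-K(z_1-z_2),
\end{equation}
so $z_1-z_2$ rotates with angular velocity $-\kappa(1+\Gamma)X^{-2-\kappa}$. Let $\xi$ be the positively oriented orthonormal coordinates with origin $z_1$ in which $z_1-z_2$ points along $e_2$. In these coordinates the velocity is $b=\nabla^\perp\Psi$, where
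\[
\Psi(\xi)=G(\xi)+X^2\Big(\Phi\big(|e_2+\xi/X|\big)-\Phi(1)\Big)+\frac\kappa2X^{-2-\kappa}|\xi|^2,\qquad\Phi(r)=\frac{r^{-\kappa}+\kappa r^2/2}{2+\kappa}.
\]
We have $\Phi'(1)=0$, $\Phi''(1)=\kappa$ and $\Phi'''(1)=-\kappa(1+\kappa)$. For $|\xi|\le L^2$ this gives
\begin{equation}\label{hill}
\Psi=\Psi_0+\frac1X\Big(\frac\kappa2\xi_1^2\xi_2-\frac{\kappa(1+\kappa)}6\xi_2^3\Big)+O\Big(\frac{1+|\xi|^4}{X^2}\Big),\qquad\Psi_0=|\xi|^{-\kappa}+\frac\kappa2\xi_2^2,
\end{equation}
and the expansion may be differentiated.

The function $\Psi_0$ has a saddle at $e_2$, with Hessian $\operatorname{diag}(-\kappa,\kappa(2+\kappa))$. The stable direction of $\nabla^\perp\Psi_0$ there is $(\sqrt{2+\kappa},1)$. Hence $\Psi$ has a saddle $\xi_*=e_2+O(1/X)$, and
\begin{equation}\label{level}
\Psi(\xi_*)=1+\frac\kappa2-\frac{\kappa(1+\kappa)}{6X}+O(X^{-2}).
\end{equation}
Let $\zeta$ be positively oriented orthonormal coordinates centered at $\xi_*$. We choose them so that the $\zeta_1$-axis is the unstable line, and $\zeta_2>0$ on the half of the stable line that points upward. Then
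\begin{equation}\label{lin}
b=(\lambda\zeta_1+\sigma\zeta_2,-\lambda\zeta_2)+O(|\zeta|^2),\qquad\lambda=\kappa\sqrt{2+\kappa}+O(1/X),\quad|\sigma|\le C.
\end{equation}

Define
\[
\mathcal S=\Big\{|\xi|\le L^2:\ |\Psi(\xi)-\Psi(\xi_*)|\le\frac1{LX}\Big\}.
\]
On $\mathcal S$ we have $\Psi_0=1+\frac\kappa2+o(1)$ as $L\to\infty$. So on this set $|\xi|>c_1:=(2+\kappa)^{-1/\kappa}$, and $\xi_2$ and $\nabla\Psi$ are bounded. Note that $c_1\le\frac12$.

\begin{lma}[No return]\label{ode}
There is $c_*\in(0,\frac1{10})$ such that the quadrants
\[
Q_+=\{\xi_1>0,\ \xi_2>1+c_*\},\qquad Q_-=\{\xi_1<0,\ \xi_2<1-c_*\}
\]
have the following property. Let $\xi:[t',t]\to\R^2$ be a Lipschitz curve with $t-t'\le L$ and $|\dot\xi-b(\xi)|\le C\delta$. Assume that $\xi(t)$ satisfies $|\zeta|\le3/X$ and $\pm\zeta_2\ge1/(LX)$. Then the curve lies in $\mathcal S\cap B_{CL}$. If moreover $t-t'\ge\frac12\sqrt L$, then $\xi(t')\in Q_\pm$.
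\end{lma}
\begin{proof}
We follow the curve backward. At time $t$ we have $|\Psi-\Psi(\xi_*)|\le CX^{-2}$. While the curve is in $\mathcal S$, its speed is bounded and $|\frac d{dt}\Psi|\le C\delta$. This proves the first claim.

Let $u=\zeta_1+\sigma\zeta_2/(2\lambda)$. In backward time, \eqref{lin} gives
\[
\dot\zeta_2=\lambda\zeta_2+O(u^2+\zeta_2^2+\delta),\qquad\dot u=-\lambda u+O(u^2+\zeta_2^2+\delta).
\]
Take a large constant $C'$ and then a small constant $y_0$. As long as $|\zeta_2|\le y_0$, the inequality $|u|\le C'(X^{-1}+\zeta_2^2)$ is preserved, and $|\zeta_2|$ grows at rate at least $\lambda/2$. So after a time $O(\log L)$ the curve reaches $\zeta_2=\pm y_0$, at distance $O(y_0^2)$ from the stable line. This point lies in $Q_\pm$ if $c_*$ is a small multiple of $y_0$.

It remains to see that the curve cannot leave $Q_\pm$ in backward time. First we check that $\mathcal S$ does not meet the vertical edges. The function $\Psi_0(0,\xi_2)$ attains its minimum $1+\frac\kappa2$ only at $\xi_2=\pm1$. This excludes the points of these edges with $\xi_2>0$. At a point of $\mathcal S$ with $\xi_1=0$ and $\xi_2<0$, the cubic term in \eqref{hill} would be positive. This would give $\Psi\ge1+\frac\kappa2-CX^{-2}$, which is incompatible with \eqref{level}.

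On the horizontal edges, points of $\mathcal S$ satisfy $|\xi|^{-\kappa}=1+\frac\kappa2(1-\xi_2^2)+o(1)$. Hence $c\le|\xi_1|\le C$. There, in forward time, $\dot\xi_2=-\kappa\xi_1|\xi|^{-2-\kappa}+o(1)$, which points strictly out of the quadrant.
\end{proof}

\subsubsection*{The datum and its evolution}
Take $0\le\Pi\le1$ smooth with $\|\Pi\|_{C^4}\le C$. We require that $\Pi=1$ on $B_{L^2}\cap\{x_2\ge1+c_*/2\}$ and that $\Pi$ is supported in $B_{2L^2}\cap\{x_2\ge1-c_*/2\}$. Our datum is
\begin{equation}\label{datum}
\vartheta_0=\omega_1^0+\Gamma\omega_2^0+a\Pi .
\end{equation}
It is nonnegative, smooth and supported in $B_{2X}$. It satisfies $\|\vartheta_0\|_{H^4}\le L^{k_3}$, with $k_3$ depending only on $\gamma$.

To prepare for the gluing, we allow the solution to have other parts far away. Let $\theta$ be an admissible solution on $[0,t_0]$, with $t_0\le L$. We say that it \emph{contains an isolated copy} of $\vartheta_0$ if, for some $\mathcal R\ge2X$,
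\begin{itemize}
\item $\theta(0)=\vartheta_0$ in $B_{4\mathcal R}$, and $\theta=0$ in $B_{4\mathcal R}\setminus B_{\mathcal R}$ at all times;
\item the field $w=v(\theta\ind_{\R^2\setminus B_{4\mathcal R}})$ satisfies $|\nabla^kw|\le L^{-k_2}$ in $B_{3\mathcal R}$ for $1\le k\le N$.
\end{itemize}

\begin{lma}\label{conf}
Let $\theta$ contain an isolated copy of $\vartheta_0$. Then $\theta\ind_{B_{\mathcal R}}=\omega_1+\Gamma\omega_2+q$, with $(\omega_1,\omega_2)\in\mathcal A$, $0\le q\le a$ and $\|q\|_{L^1}\le CaL^4$. In the coordinates $\xi$ and $\zeta$ defined by the centers $z_1(t),z_2(t)$, the following holds.
\begin{itemize}
\item[(i)] In a fixed neighborhood of $\xi_*$ we have $\theta=q$, and $q$ is transported by $b+v(q)+e$. The field $e$ is divergence free, and $|\nabla^ke|\le C_k\delta$ for $0\le k\le N$.
\item[(ii)] For $t\ge\frac12\sqrt L$ and $|\zeta|<3/X$, we have $q=a$ if $\zeta_2>1/(LX)$, and $q=0$ if $\zeta_2<-1/(LX)$.
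\end{itemize}
\end{lma}
\begin{proof}
\emph{Step 1. The bootstrap assumption.} We measure the distance to the vortices by
\[
h_1(\xi)=r_0^{-1}\Psi_0(\xi)^{-1/\kappa}\quad(|\xi|<c_1),\qquad h_2(\xi)=\frac{20}X|\xi+Xe_2|.
\]
We put $h_1=\infty$ for $|\xi|\ge c_1$. The constant $r_0$ is so small that $\{h_1\le9\}\subset B_{c_1/2}$. On $\{1\le h_i\le9\}$ we have
\begin{equation}\label{hinv}
|\nabla h_i|+|\nabla b|\le C,\qquad|b\cdot\nabla h_i|\le C/X.
\end{equation}

Assume that on $[0,t_1]$ there are Lipschitz curves $z_1,z_2$, starting at the initial centers, with these properties:
\begin{itemize}
\item $||z_1-z_2|-X|\le1$;
\item in the associated coordinates, $\theta=0$ on both rings $\{4<h_i<6\}$;
\item $z_i$ is the center of mass of $\theta\ind_{\{h_i<5\}}$.
\end{itemize}
This holds for $t_1=0$. Write the parts of $\theta$ inside the rings as $\omega_1$ and $\Gamma\omega_2$, and call $q$ the rest of $\theta\ind_{B_{\mathcal R}}$. The three parts are separated by vacuum. So each one is transported by $v(\theta)$ and keeps its mass. By admissibility, $(\omega_1,\omega_2)\in\mathcal A$ and $0\le q\le a$.

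\emph{Step 2. The cores stay concentrated.} The function $\omega=\omega_1+\Gamma\omega_2$ is transported by $v(\omega)+w'$, where $w'=w+v(q)$. The field $w'$ is smooth near $\supp\omega$, and its Lipschitz constant on $\supp\omega$ is at most $L^{C-k_2}$. We claim that
\begin{align*}
\frac d{dt}E(\omega)&=\iint\nabla G(x-y)\cdot\big(w'(x)-w'(y)\big)\,\omega(x)\omega(y)\,dx\,dy,\\
\frac d{dt}I(\omega)&=2\iint(x-y)\cdot\big(w'(x)-w'(y)\big)\,\omega(x)\omega(y)\,dx\,dy.
\end{align*}
The second identity follows from \eqref{sym}, whose right side vanishes for $\varphi=x_1$, $x_2$ and $|x|^2$. For the first, replace $G$ by a mollification $G_\ell$. The self-interaction contributes $2\int\omega\,v(\omega)\cdot\nabla G_\ell*\omega$. Its time integral tends to zero, because $v(\omega)\in L^2$ near $\supp\omega$ and $v(\omega)$ is perpendicular to $\nabla G*\omega$.

It follows that $|\frac d{dt}\mathcal F|\le L^{C-k_2}\rho^{-2}$. If $k_2$ is large, then $\mathcal F\ge\mathcal F_*-\Delta$ on $[0,t_1]$, and \eqref{conc} holds there.

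\emph{Step 3. The velocity.} By \eqref{sym}, a vortex does not move its own center of mass. Together with \eqref{conc}, this shows that $z_1$ and $z_2$ solve \eqref{pv} up to the common velocity $w(z_1)$ and an error $L^C(\rho^{\kappa/2}+L^{-k_2})$. Away from its core, the field of each vortex is that of a point vortex, up to an error of the same size. We choose $k_1$ and $k_2$ so that these errors, multiplied by $X$, are smaller than $\delta$.

In the coordinates $\xi$, the velocity is then
\begin{equation}\label{vel}
\begin{array}{ll}
b+v(q)+O(\delta)&\text{on }\{|\xi|\le2X,\ h_1\ge5,\ h_2\ge5\},\\[1mm]
b+v(D_i)+O(\delta)&\text{on }\{\frac32\le h_i\le5\},\quad\text{where }D_i=\theta\ind_{\{1<h_i<5\}}.
\end{array}
\end{equation}
Near $\xi_*$, the derivatives of the error up to order $N$ obey the same bound. This will give (i).

\emph{Step 4. Supports follow the model flow.} Put $D_*=(a-q)\ind_{\{|\xi|<2X\}}\ge0$. The function $q+D_*$ is constant on $\{|\xi|<2X\}$, so $v(q)=-v(D_*)+O(aX)$ on $\{|\xi|\le X\}$. Consider one of the following cases:
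\begin{itemize}
\item $D=D_i$ and $2\le h_i(\xi)\le4$;
\item $D=q$ and $6\le h_i(\xi)\le8$ for some $i$;
\item $D=q$ or $D=D_*$, and $\xi\in\mathcal S\cap B_{CL}$.
\end{itemize}
Let $\phi_t$ be the flow of $b$. We claim that there is a constant $\tau_0>0$ such that, for $0<\tau\le\min\{\tau_0,t\}$,
\begin{equation}\label{chain}
\xi\in\supp D(t)\quad\Longrightarrow\quad\operatorname{dist}\big(\phi_{-\tau}(\xi),\supp D(t-\tau)\big)\le\delta .
\end{equation}
To see this, apply Lemma \ref{vac} with $r=\delta$ along the orbit of $b$ that ends at $\xi$. The tube stays in the region where the relevant line of \eqref{vel} holds and $|\nabla b|\le C$. So the drift differs from the velocity of the orbit by at most $C\delta\le\delta/(8\tau_0)$.

For $D_i$ we may take $A=\Gamma\rho^{-2}$ and $m=\Gamma\Delta$. By the definition of $\Delta$, the left side of \eqref{vacsmall} is then at most $C\Gamma\rho\,\delta^{-4}$. For $q$ and $D_*$ it is at most $CaX^2\delta^{-4}$. Both are small if $k_1$ and $k_2$ are large, and \eqref{chain} follows.

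\emph{Step 5. Closing the bootstrap.} We iterate \eqref{chain} back to time zero, in at most $CL$ steps. By \eqref{hinv}, $h_i$ changes in total by at most $CL(X^{-1}+\delta)=o(1)$. Since $\vartheta_0=0$ on $\{1\le h_i\le9\}$, we conclude that $\theta=0$ on $\{3\le h_i\le7\}$ throughout $[0,t_1]$. The bound on $|z_1-z_2|$ is improved by \eqref{conc}.

By \eqref{speed}, slightly thinner rings remain empty for an additional time that does not depend on $t_1$. During that time the centers of mass have bounded speed, by \eqref{sym}. So the assumption of Step 1 extends to $[0,t_0]$ in finitely many steps.

\emph{Step 6. Proof of (ii).} Suppose that a point with $|\zeta|<3/X$ and $\zeta_2>1/(LX)$ lies in $\supp D_*(t)$, for some $t\ge\frac12\sqrt L$. Iterate \eqref{chain} with a step $\tau\in[\tau_0/2,\tau_0]$ that divides $t$. If we spread each jump linearly over its step, we obtain a curve with $|\dot\xi-b(\xi)|\le C\delta$. By Lemma \ref{ode}, this curve stays in $\mathcal S\cap B_{CL}$, so the iteration continues to time zero. It ends at a point of $\supp D_*(0)\cap Q_+\cap B_{CL}$. This is impossible, since $\Pi=1$ near such a point.

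The same argument with $q$ and $Q_-$ proves the other half.
\end{proof}

\subsection{Proof of the strong ill-posedness}\label{proof1}
\begin{prp}\label{main}
There is $k_4$, depending only on $\gamma$, with the following property. If $\theta$ contains an isolated copy of $\vartheta_0$, then
\[
[\theta(t)]_{s,p}\ge L^{M(s-\frac1p-\gamma')-k_4}\qquad\text{for all }\sqrt L\le t\le t_0,\quad0<s<2,\quad1\le p\le\infty .
\]
\end{prp}
\begin{proof}
Use the coordinates $(x,y)=X\zeta$, and let $f=(q/a)\ind_Q$. We apply Lemma \ref{front} from time $\frac12\sqrt L$, with $\varepsilon=1/L$ and $\mu=aX^\kappa$.

By \eqref{lin} and Lemma \ref{conf}(i), the rescaled field $b+e$ differs from $(\lambda x+\sigma y,-\lambda y)$ by $O(X^{-1}+X\delta)$ in $C^N(Q')$. The part of $q$ outside $Q$ adds a field of size $O(\mu X^2L^4)$ in $C^N(Q')$. For $k_2$ large, the sum of these errors is less than $\varepsilon$, and $\mu\le\varepsilon^{1+M\gamma'}$. The remaining hypothesis is Lemma \ref{conf}(ii).

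So, for $t\ge\sqrt L$, the function $f$ is within $C_ML^{-M}$ of some $\ind_{\{y>g(x)\}}$ in $L^1(Q\cap\{|x|<\frac12\})$. Let $\ell=8C_ML^{-M}$ and $z=(0,\ell)$. The strip $\{|x|<\frac12,\ -\ell<y-g(x)<0\}$ has area $\ell$. On it, the second difference of $\ind_{\{y>g\}}$ with step $z$ equals $1$. Hence the second difference of $f$ has $L^1$ norm at least $\ell/2$ on the strip. By H\"older's inequality, its $L^p$ norm there is at least $\frac12\ell^{1/p}$. In the original variables,
\[
[\theta(t)]_{s,p}\ge\tfrac12\,a\,X^{s-2/p}\,\ell^{1/p-s}.
\]
This proves the claim with $k_4=k_2+21$.
\end{proof}

If $\vartheta$ is an admissible solution, then so is $\Omega r^\kappa\vartheta((x-x_0)/r,\Omega t)$ for all $\Omega,r>0$. For $\Omega\ge1\ge r$, the rescaled datum $\theta_0=\Omega r^\kappa\vartheta_0((\cdot-x_0)/r)$ satisfies
\begin{equation}\label{scale}
\|\theta_0\|_{H^\beta}\le C\Omega\,r^{2+\gamma-\beta}L^{k_3},\qquad\|\theta_0\|_{C^\alpha}\le C\Omega\,r^{1+\gamma-\alpha}L^{k_3}
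\end{equation}
for $0\le\beta<2+\gamma$ and $0\le\alpha<1+\gamma$. The rescaling multiplies $[\,\cdot\,]_{s,p}$ by $\Omega r^{\kappa+2/p-s}\ge r^4$.

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $\gamma'\in(\gamma_+,1)$ with $\gamma'<s-\frac1p$. Rescale \eqref{datum} with $\Omega=L^{3/4}$ and $r=L^{-\sqrt M}$. By \eqref{speed} with a large radius, any admissible solution with this datum has compact support on bounded time intervals. After undoing the scaling, it therefore contains an isolated copy of $\vartheta_0$, with $w=0$. From \eqref{scale} and Proposition \ref{main},
\[
\|\theta_0\|_{H^\beta}\le CL^{1+k_3-\sqrt M(2+\gamma-\beta)},\qquad
[\theta(t)]_{s,p}\ge L^{M(s-\frac1p-\gamma')-4\sqrt M-k_4}
\]
for $L^{-1/4}\le t\le L^{1/4}$. Fix $M$ so that the first exponent is negative and the second is positive, and then take $L$ large.
\end{proof}

\section{Non-existence of regular solutions for gSQG}\label{non}
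We first check that the solutions of interest are admissible. By a vanishing viscosity limit we mean a weak limit, along a sequence $\nu\to0$, of the solutions of $\partial_t\theta^\nu+v(\theta^\nu)\cdot\nabla\theta^\nu=\nu\Delta\theta^\nu$ with datum $\theta_0$. (In this equation and in the next proof, $\Delta$ is the Laplacian.)

\begin{lma}\label{adm}
Let $0\le\theta_0\in L^1\cap L^\infty$.
\begin{itemize}
\item[(i)] If $\gamma\le0$, every vanishing viscosity limit is an admissible solution.
\item[(ii)] For any $\gamma\in(-1,1)$, a weak solution that belongs to one of the spaces \eqref{classes} is admissible.
\end{itemize}
\end{lma}
\begin{proof}
(i) The functions $\theta^\nu$ are nonnegative and bounded in $L^\infty_t(L^1\cap L^\infty)$. Their velocities are bounded in $L^\infty_tL^2_{loc}$. As in \cite{Res}, the convergence is weak at every time and the limit is a weak solution. This can also be seen from \eqref{sym}.

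Let $\varphi$ be as in Definition \ref{def}, let $Z=\{0<\varphi<1\}$, and let $k=\sup_{\{\varphi(\cdot,0)>0\}}\theta_0$. Since $\theta^\nu\ge0$ and its weak limit vanishes on $Z$, we have $\theta^\nu\to0$ strongly in $L^2(Z)$. The function $(\theta^\nu-k)_+\le\theta^\nu$ is a subsolution, so
\[
\int(\theta^\nu(t)-k)_+\,\varphi(t)\le\iint_Z\theta^\nu\,\big|\partial_t\varphi+v(\theta^\nu)\cdot\nabla\varphi+\nu\Delta\varphi\big|\longrightarrow0.
\]
Weak lower semicontinuity gives (b).

(ii) We use the commutator argument of \cite{CET}. Write $v=v(\theta)$ and mollify at scale $\ell$:
\[
\partial_t\theta_\ell+v_\ell\cdot\nabla\theta_\ell=-\dv R_\ell,\qquad R_\ell=(v\theta)_\ell-v_\ell\theta_\ell .
\]
The commutator $R_\ell$ is an average of products of an increment of $v$ and an increment of $\theta$. The following bounds hold locally in space-time.
\begin{itemize}
\item In the first space, $\theta,v\in L^2_tH^{s'}_{loc}$ for some $s'\in(\frac12,1)$, and $\theta$ is bounded. So $\|R_\ell\|_{L^2}\|\nabla\theta_\ell\|_{L^2}=O(\ell^{2s'-1})$.
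\item In the second, $\theta$ and $v$ are locally in $L^3_tB^{s'}_{3,\infty}$ for some $s'\in(\frac13,1)$. So $\|R_\ell\|_{L^{3/2}}\|\nabla\theta_\ell\|_{L^3}=O(\ell^{3s'-1})$.
\item In the third we may assume $s<\min\{1,1+\gamma\}$. Then $v\in L^\infty_tC^{s-\gamma}$, and $|R_\ell||\nabla\theta_\ell|=O(\ell^{3s-\gamma-1})$.
\end{itemize}
In each case $R_\ell\cdot\nabla\theta_\ell\to0$ in $L^1_{loc}$. Hence, for $F\in C^2$, the function $F(\theta)$ is transported by $v$ and has datum $F(\theta_0)$. By approximation, the same holds for $F(\theta)=(\theta-k)_+$, which gives (b).

It also holds for the negative part of $\theta$. In all three cases $v\theta\in L^1(\R^2\times(0,t_0))$, so the integral of the negative part is conserved. This gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $j\ge11$, let $\vartheta_{0,j}$ be the datum \eqref{datum} with parameters $M_j=j^2$, $\gamma_j'\downarrow\gamma_+$ and $L_j\ge2^j$. Each $L_j$ may be taken as large as we need. Let $r_j=L_j^{-j}$, and define
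\[
\theta_0=\sum_{j\ge j_0}\Omega_jr_j^\kappa\,\vartheta_{0,j}\Big(\frac{x-x_j}{r_j}\Big).
\]
We choose $\Omega_j$, the centers $x_j$ and auxiliary radii $d_j$ in one of two ways.
\begin{itemize}
\item[(I)] $\Omega_j=L_j^{3/4}$ and $d_j=L_j^{k_2}$. The centers are such that the balls $B_{10d_j}(x_j)$ are disjoint.
\item[(II)] $\Omega_j=L_j^{k_2+1}$, $d_j=2^{-j}/100$ and $x_j=(2^{-j},0)$.
\end{itemize}
In both cases the $j$-th term is supported in $B_{d_j}(x_j)$, and the other terms vanish in $B_{10d_j}(x_j)$.

By \eqref{scale}, the $H^\beta$ norm of the $j$-th term is at most $CL_j^{k_2+k_3+1-j(2+\gamma-\beta)}$. Similar bounds hold in $C^\alpha$ and in $L^1$. So the series converges in all the stated spaces, and its sum is small in any given one if $j_0$ is large. The claims on smoothness and support are clear.

Let $\theta$ be an admissible solution on $[0,t_0]$, with $\|\theta(t)\|_{L^1}+\|\theta(t)\|_{L^\infty}\le A$. By \eqref{speed}, it vanishes on $\{2d_j\le|x-x_j|\le9d_j\}$ up to time $cA^{-1}\min\{d_j^2,d_j^4\}$. If the $L_j$ grow fast enough, then for all large $j$ this time exceeds $L_j/\Omega_j$.

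Now undo the $j$-th scaling and take $\mathcal R=2d_j/r_j$. In $B_{3\mathcal R}$, the field of the other parts satisfies
\[
|\nabla^kw|\le C_kA\,\Omega_j^{-1}\,(r_j/d_j)^{k-1}\,d_j^{-2-\kappa},\qquad1\le k\le4M_j+2 .
\]
We choose $L_j$, independently of $\theta$, so that the right side is at most $Aj^{-1}L_j^{-k_2}$. For all large $j$, the rescaled solution then contains an isolated copy of $\vartheta_{0,j}$. Proposition \ref{main} gives
\begin{equation}\label{final}
[\theta(t)]_{s,p}\ge L_j^{\,j^2(s-\frac1p-\gamma_j')-4j-k_4}\qquad\text{for }\ \frac{\sqrt{L_j}}{\Omega_j}\le t\le\min\Big\{t_0,\frac{L_j}{\Omega_j}\Big\}.
\end{equation}
If $(s,p)$ satisfies \eqref{range}, the exponent tends to infinity with $j$.

In case (I), each $t\in(0,t_0]$ lies in the interval of \eqref{final} for all large $j$. Hence $[\theta(t)]_{s,p}=\infty$. In case (II), this interval has length at least $\frac12L_j^{-k_2}$ for large $j$. Hence $\int_0^{t_0}[\theta(t)]_{s,p}\,dt=\infty$. The statement on vanishing viscosity limits follows from Lemma \ref{adm}(i), taking $p=\infty$ and $p=2$.
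\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $\theta$ is a weak solution in one of the spaces \eqref{classes}. We may assume that $s<2$. Take $p=2$, $3$ or $\infty$, according to the space. Then $(s,p)$ satisfies \eqref{range}, and $\int_0^{t_0}[\theta(t)]_{s,p}\,dt<\infty$. By Lemma \ref{adm}(ii), $\theta$ is admissible. This contradicts Theorem \ref{T2}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACM} G. Alberti, G. Crippa, A. L. Mazzucato, Loss of regularity for the continuity equation with non-Lipschitz velocity field, \emph{Ann. PDE} 5 (2019).
\bibitem{BNL} G. R. Burton, H. J. Nussenzveig Lopes, M. C. Lopes Filho, Nonlinear stability for steady vortex pairs, \emph{Comm. Math. Phys.} 324 (2013).
\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo, J. Wu, Generalized surface quasi-geostrophic equations with singular velocities, \emph{Comm. Pure Appl. Math.} 65 (2012).
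\bibitem{CMX} Q. Chen, C. Miao, Y. Xie, Instantaneous gap loss of Sobolev regularity for the surface quasi-geostrophic equation, arXiv:2610.12011.
\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{CMT} P. Constantin, A. J. Majda, E. Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994).
\bibitem{Cor} D. C\'ordoba, Nonexistence of simple hyperbolic blow-up for the quasi-geostrophic equation, \emph{Ann. of Math.} 148 (1998).
\bibitem{CDLM} D. C\'ordoba, \'O. Dom\'inguez, J. Lucas-Manch\'on, L. Mart\'inez-Zoroa, Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime, arXiv:2608.17192.
\bibitem{CLM} D. C\'ordoba, J. Lucas-Manch\'on, L. Mart\'inez-Zoroa, Strong ill-posedness and non-existence in Sobolev spaces for generalized-SQG, arXiv:2502.06357.
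\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa, Non existence and strong ill-posedness in $C^k$ and Sobolev spaces for SQG, \emph{Adv. Math.} 407 (2022).
\bibitem{CMO} D. C\'ordoba, L. Mart\'inez-Zoroa, W. S. O\.za\'nski, Instantaneous continuous loss of regularity for the SQG equation, arXiv:2409.18900.
\bibitem{DGR} M. Dai, V. Giri, R.-O. Radu, An Onsager-type theorem for SQG, arXiv:2407.02582.
\bibitem{HK} S. He, A. Kiselev, Small scale creation for solutions of the SQG equation, \emph{Duke Math. J.} 170 (2021).
\bibitem{HKZ} W. Hu, I. Kukavica, M. Ziane, Sur l'existence locale pour une \'equation de scalaires actifs, \emph{C. R. Math. Acad. Sci. Paris} 353 (2015).
\bibitem{ISG} D. Iftimie, T. C. Sideris, P. Gamblin, On the evolution of compactly supported planar vorticity, \emph{Comm. Partial Differential Equations} 24 (1999).
\bibitem{IL} P. Isett, S. Looi, A proof of Onsager's conjecture for the SQG equation, arXiv:2407.02578.
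\bibitem{JK} I.-J. Jeong, J. Kim, Strong ill-posedness for SQG in critical Sobolev spaces, \emph{Anal. PDE} 17 (2024).
\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).
\bibitem{MP} C. Marchioro, M. Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993).
\bibitem{Res} S. G. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.
\bibitem{SV} T. C. Sideris, L. Vega, Stability in $L^1$ of circular vortex patches, \emph{Proc. Amer. Math. Soc.} 137 (2009).
\bibitem{Tur} B. Turkington, On the evolution of a concentrated vortex in an ideal fluid, \emph{Arch. Rational Mech. Anal.} 97 (1987).
\bibitem{WP} Y. H. Wan, M. Pulvirenti, Nonlinear stability of circular vortex patches, \emph{Comm. Math. Phys.} 99 (1985).
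\bibitem{Wu} J. Wu, Solutions of the 2D quasi-geostrophic equation in H\"older spaces, \emph{Nonlinear Anal.} 62 (2005).
\end{thebibliography}

\end{document}
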